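\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\CUT}{\operatorname{CUT}}
\newcommand{\MET}{\operatorname{MET}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\diag}{\operatorname{diag}}

\title{A Near-Cubic Lower Bound for Linear Relaxations\\ of Cut Problems with Finite Integrality Gap}
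\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how large a linear program must be to
approximate multicut, sparsest cut, min uncut, or correlation clustering on $n$
vertices. The standard relaxations use $\Theta(n^3)$ triangle inequalities and
have integrality gap $O(\log n)$. We show that every LP relaxation with a
\emph{finite} gap has
\[
  \Omega\bigl(n^3/\log^3 n\bigr)
\]
inequalities. The gap may be any function of $n$, and no assumption is made on
symmetry, auxiliary variables, or coefficients. The same bound holds for
monotone linear programs that detect a triangle. For guarantees with a fixed
margin we remove the logarithms and obtain the exact exponent for constraint
satisfaction problems: a guarantee that Sherali--Adams misses at degree $d$
requires $\Omega(n^{d+1})$ inequalities.
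\end{abstract}

\section{Introduction}
Triangle inequalities underlie the basic linear relaxations for graph
partitioning. Let $\CUT_n$ be the convex hull of the incidence vectors of the
cuts of $K_n$. The \emph{metric polytope} $\MET_n\supseteq\CUT_n$ is defined by
\[
  y_{uv}\le y_{ut}+y_{tv},\qquad y_{uv}+y_{ut}+y_{tv}\le2
  \qquad\text{for distinct }u,v,t\in[n];
\]
see \cite{BM}. These inequalities, or those of the first kind together with
bounds on the variables, give relaxations with integrality gap $O(\log n)$ for
sparsest cut \cite{LR,LLR,AR}, for multicut and min uncut \cite{GVY}, and for
correlation clustering \cite{CGW,DEFI}. Their cubic number is a well-known
obstacle to solving the relaxations; see, e.g., \cite{VGWS}.

One may hope to replace them by a smaller system with auxiliary variables, in
particular if one accepts a larger gap. Write $s(n,g)$ for the least number of
inequalities in an LP relaxation with gap at most $g$ for one of these
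problems. For $g\ge C\log n$, with a suitable constant $C$, the bounds we are
aware of are the dimension bound and the size of the standard relaxation:
\[
  \Omega(n^2)\le s(n,g)\le O(n^3).
\]
We prove that the upper bound is essentially correct for all such $g$ at once.

\begin{theorem}[Main theorem]\label{thm:main}
Every LP relaxation with finite integrality gap for min uncut, multicut,
correlation clustering, or sparsest cut on $n$ vertices has
$\Omega(n^3/\log^3n)$ inequalities. Hence, uniformly for $C\log n\le g<\infty$,
\[
  \Omega\bigl(n^3/\log^3n\bigr)\le s(n,g)\le O(n^3).
\]
\end{theorem}

Thus the best achievable gap drops from infinity to $O(\log n)$ within a
polylogarithmic window of sizes. In polyhedral terms, let $R\supseteq\CUT_n$ be
the projection of a polyhedron with $r$ inequalities. We show that for all but
$O(r\log^3n+n^2\log n)$ triples $\{u,v,t\}$, the set $R$ contains a point with
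$y_{uv}+y_{ut}+y_{tv}\ge3$.

The proof starts from a signed measure on the cuts of a triangle that has
nonnegative marginals on pairs and cuts all three edges. Signed combinations of
this kind go back to Yannakakis \cite{Yannakakis}. Chan, Lee, Raghavendra, and
Steurer \cite{CLRS} transferred them to general LPs by approximating each slack
function by a function of few variables. An approximation is not enough for us,
since the LP may exclude the signed measure by an arbitrarily small margin.

We therefore split the slack functions exactly into pieces, each attached to a
few vertices. On most pieces the signed measure is positive with room to spare.
The remaining pieces vanish whenever a particular edge is cut, and we use
nothing else about them except the dimension of their span. If the LP is small,
this dimension is much less than $n$ for a typical edge. After reweighting, so
small a space cannot tell the third vertices on one side of a random cut from
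those on the other side. This contradicts the positivity on the other pieces.
All estimates are homogeneous, so the size of the margin never enters.

\paragraph{Scope of the lower bound.}
As usual for extended formulations, the feasible region may depend on $n$, while
the edge weights enter only through the objective. For multicut it may also
depend on the demand pairs. Our instances have general demands in sparsest cut
and need not be complete graphs in correlation clustering; we make no claim for
uniform demands or for unweighted complete instances. We do not know whether the
factor $\log^3n$ can be removed.

\paragraph{Monotone programs, fixed margins, and SDPs.}
We complement Theorem~\ref{thm:main} in three directions.
\begin{enumerate}
\item A monotone linear program that distinguishes triangles from complete
bipartite graphs has $\Omega(n^3/\log^3n)$ inequalities
(Corollary~\ref{cor:monotone}).
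\item When the margin is fixed, a simpler argument gives bounds that are tight
up to constants. The pattern matrix of a fixed nonnegative function has
nonnegative rank $\Theta(n^k)$, where $k$ is its conical junta degree. It
follows that the Sherali--Adams hierarchy has optimal size degree by degree
(Corollaries~\ref{cor:pattern} and~\ref{cor:csp}). For feedback arc set we
obtain $n^3/g^{O(1)}$, and there a dependence on $g$ is unavoidable.
\item Together with known constructions, Theorem~\ref{thm:main} separates LPs
from SDPs for min uncut: matrix order $n$ suffices for a finite gap, and order
$O(n^2)$ for gap $O(\log n)$ (Section~\ref{sec:sdp}).
\end{enumerate}

\subsection*{Related work}

\paragraph{Extended formulations.}
Yannakakis \cite{Yannakakis} expressed LP size through nonnegative
factorizations, and Fiorini et al.\ \cite{FMPTW} proved that exact formulations
of $\CUT_n$ have exponential size. We use the model of relaxations developed in
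\cite{BFPS,CLRS,BPZ}. Another prominent gap between $n^2$ and $n^3$ concerns the
spanning tree polytope. There Pelleriti and Pokutta \cite{PP} prove a
superquadratic bound, and a near-cubic one is announced under the same arXiv
number. Our proofs are independent of that work.

\paragraph{General LPs and Sherali--Adams.}
The closest earlier results compare general LPs with the hierarchy of Sherali
and Adams \cite{SA}. For constraint satisfaction problems and fixed $d$, LPs of
size $n^{d/2}$ are no stronger than degree $d$ \cite{CLRS}. Lee, Raghavendra,
and Steurer \cite{LRS} bound the nonnegative rank of the pattern matrix of a
function of conical junta degree $k$ from below by
$\Omega((n/\log n)^{k-1})$. For a triangle we have $k=3$, so neither result
exceeds the dimension bound, and both need a margin. Later work treats growing
degree and exponential size, for LPs \cite{KMR} and for SDPs \cite{KL}. Our
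decomposition into pieces and the argument in Section~\ref{sec:margin} build on
the junta method of \cite{CLRS}.

\paragraph{Monotone computation.}
Monotone linear programs were introduced by Oliveira and Pudl\'ak \cite{OP}.
Hrube\v s \cite{Hrubes} related monotone computation to nonnegative
factorizations with an arbitrarily small margin, which is the regime of
Theorem~\ref{thm:main}. Our bound for triangle detection has the same order as
the bound of Alon and Boppana \cite{AB} for monotone Boolean circuits.

\paragraph{Reweighting and sampling.}
Lemma~\ref{lem:reweight} is a version for several subspaces of the radial
isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}.
Lemma~\ref{lem:halves} follows Talagrand's argument for sampling subspaces of
$\ell_1$ \cite{Talagrand}, in the form given by Cohen and Peng \cite{CP}. We
prove the versions that we need.

\section{Preliminaries}
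Expectations refer to the uniform measure. Unless stated otherwise, implied
constants are absolute.

\subsection{The four cut problems}
A vector $x\in\{\pm1\}^n$ describes a cut of $K_n$. For $T\subseteq[n]$ write
$x^T=\prod_{v\in T}x_v$, and write $x_T$ for the restriction of $x$ to $T$. For
a pair $e=\{u,v\}$ let $N_e(x)=\one[x_u=x_v]$ indicate that $e$ is uncut. All
edge weights below are nonnegative.

In \emph{min uncut} we seek a cut that minimizes the weight of the uncut edges.
In \emph{multicut} we seek a cheapest edge set whose deletion separates given
demand pairs. We fix these pairs to be a maximum matching of $K_n$, which only
strengthens the lower bound. In \emph{correlation clustering} the edges also
carry signs, and we seek a partition that minimizes the weight of positive edges
between parts plus negative edges inside parts. In \emph{sparsest cut} we are
given capacities $c$ and demands $d$, and we minimize the ratio of capacity to
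demand over all cuts with positive demand.

\subsection{LP relaxations}

\begin{definition}[LP relaxation]\label{def:lp}
An \emph{LP relaxation of size $r$} consists of a polyhedron $Q$ defined by $r$
inequalities and any number of equations, a point $p_s\in Q$ for every solution
$s$, and an affine function $\ell_I$ for every instance $I$, such that
$\ell_I(p_s)$ is the cost of $s$ in $I$. Its value is $\LP(I)=\inf_Q\ell_I$. It
has \emph{gap at most $g$} if $\LP(I)\ge\OPT(I)/g$ for all $I$.
\end{definition}

For sparsest cut, the capacity and the demand of a cut are represented by affine
functions $\ell_c$ and $\ell_d$, and the value is the supremum of all $\rho$
such that $\ell_c-\rho\ell_d\ge0$ on $Q$. The only consequence of a finite gap
that we use is that $\OPT(I)>0$ implies $\LP(I)>0$.

Let $a_i(s)\ge0$ be the slack of the $i$th inequality at $p_s$. We call
$a_1,\dots,a_r$ the \emph{slack functions}. The affine form of Farkas' lemma
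gives the following standard fact.

\begin{lemma}[Dual representation]\label{lem:farkas}
If an affine function $\ell$ is bounded below on $Q$, then there are
$\lambda_1,\dots,\lambda_r\ge0$ such that
$\ell(p_s)=\inf_Q\ell+\sum_i\lambda_ia_i(s)$ for every solution $s$.
\end{lemma}

\subsection{Two inequalities}
Let $\Sigma$ be an alphabet of size $q$. A function $a:\Sigma^n\to\R$ has the
orthogonal decomposition $a=\sum_{T\subseteq[n]}a^{=T}$ determined by
$\E[a\mid x_S]=\sum_{T\subseteq S}a^{=T}$. Its degree is the largest $|T|$ with
$a^{=T}\ne0$. For $\Sigma=\{\pm1\}$ we have $a^{=T}=\E[ax^T]\,x^T$.

\begin{theorem}[Hypercontractivity; {\cite[Theorem~10.21]{ODonnell}}]\label{thm:hyper}
If $p:\Sigma^n\to\R$ has degree at most $j$ and $s\ge2$, then
$\|p\|_s\le(sq)^{j/2}\|p\|_2$.
\end{theorem}

\begin{corollary}[Level inequality]\label{cor:level}
If $a:\Sigma^n\to[0,1]$ has mean $\mu>0$, then
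\[
  \sum_{|T|\le j}\|a^{=T}\|_2^2\le 9\mu^2\bigl(q(2+\ln(1/\mu))\bigr)^j.
\]
\end{corollary}
\begin{proof}
Put $p=\sum_{|T|\le j}a^{=T}$ and $s=2+\ln(1/\mu)$. H\"older's inequality and
Theorem~\ref{thm:hyper} give
$\|p\|_2^2=\E[ap]\le\mu^{1-1/s}\|p\|_s\le3\mu(sq)^{j/2}\|p\|_2$.
\end{proof}

\begin{theorem}[Contraction principle; {\cite[Theorem~4.12]{LT}}]\label{thm:contraction}
Let $I$ be finite, let $K\subseteq\R^I$ be bounded, and let $\sigma$ be uniform
in $\{\pm1\}^I$. If $G:\R_+\to\R_+$ is convex and increasing, then
\[
  \E\,G\Bigl(\tfrac12\sup_{\xi\in K}\Bigl|\sum_{t\in I}\sigma_t|\xi_t|\Bigr|\Bigr)
  \le\E\,G\Bigl(\sup_{\xi\in K}\Bigl|\sum_{t\in I}\sigma_t\xi_t\Bigr|\Bigr).
\]
\end{theorem}

\section{Building the signed certificate}\label{sec:build}
We first describe the certificate on a single triangle and then carry it over to
arbitrary slack functions on $n$ vertices. Throughout this section, let
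$n\ge17$, $L=\ln n$, and $r\le n^3$. Fix functions
$a_1,\dots,a_r:\{\pm1\}^n\to\R_+$ and put $a_0=1$.

\subsection{The certificate on three vertices}
For a triple $\tau\subseteq[n]$ define
\[
  f_\tau=\sum_{e\subset\tau}N_e,\qquad D_\tau=1-\sum_{e\subset\tau}x^e,
\]
where $e$ ranges over the three pairs in $\tau$. If $x$ is constant on $\tau$,
then $f_\tau=3$ and $D_\tau=-2$. Otherwise exactly one pair is uncut,
$f_\tau=1$, and $D_\tau=2$.

The signed density $D_\tau$ has mean one, and its marginal on a pair $e$ is
$1-x^e\ge0$. This marginal vanishes when $e$ is uncut. Hence
$\E[D_\tau f_\tau]=0$, although $f_\tau\ge1$ everywhere.

\begin{definition}[Refuted triple]
The functions $a_1,\dots,a_r$ \emph{refute} $\tau$ if there are
$\varepsilon_\tau>0$ and $\lambda_{\tau,i}\ge0$ such that
\begin{equation}\label{eq:refute}
  f_\tau=\varepsilon_\tau+\sum_{i=1}^r\lambda_{\tau,i}\,a_i
  \qquad\text{on }\{\pm1\}^n.
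\end{equation}
\end{definition}

\subsection{Reweighting}
Call a subspace $V\subseteq\R^I$ \emph{$\alpha$-spread} if all diagonal entries
of the orthogonal projector onto $V$ are at most $\alpha$. For $w\in\R_+^I$
write $wV=\diag(w)V$. We will use the next lemma twice, first to weight the cuts
and then to weight the triples.

\begin{lemma}[Simultaneous reweighting]\label{lem:reweight}
Let $V_1,\dots,V_m\subseteq\R^I$ be subspaces with
$\sum_j\dim V_j<\alpha|I|$. Then there is a nonzero $w\in\R_+^I$ such that every
$wV_j$ is $\alpha$-spread.
\end{lemma}
\begin{proof}
For $A\subseteq I$ let $\rho(A)=\sum_j\dim(V_j|_A)$, where $V_j|_A$ is the
projection onto the coordinates in $A$. Choose an inclusion-minimal nonempty $A$
with $\rho(A)<\alpha|A|$, and put $\beta=\rho(A)/|A|<\alpha$. Discard the $j$
with $V_j|_A=0$. For the others, let the columns of $\Phi_j$ form a basis of
$V_j|_A$. For $s\in\R^A$ set
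\[
  \Psi(s)=\sum_j\ln\det\bigl(\Phi_j^{\mathsf T}\diag(\exp s)\Phi_j\bigr)
          -\beta\sum_{t\in A}s_t.
\]

\emph{The minimum is attained.}
By the choice of $\beta$, adding a constant to all coordinates does not change
$\Psi$. We may therefore assume $\min_ts_t=0$. Put $A_\theta=\{t:s_t>\theta\}$.
By the Cauchy--Binet formula, the $j$th determinant is a sum of terms
$c_{j,B}\exp(\sum_{t\in B}s_t)$ over the row bases $B$ of $\Phi_j$, with
constants $c_{j,B}>0$. The basis chosen greedily in order of decreasing $s_t$
has $|B\cap A_\theta|=\dim(V_j|_{A_\theta})$ for all $\theta$. Keeping only its
term gives, with $C_0$ independent of $s$,
\[
  \Psi(s)\ge-C_0+\int_0^{\max s}\bigl(\rho(A_\theta)-\beta|A_\theta|\bigr)\,d\theta
  \ge-C_0+(\alpha-\beta)\max_ts_t.
\]
The last step uses minimality: for $0\le\theta<\max s$, the set $A_\theta$ is a
nonempty proper subset of $A$, so $\rho(A_\theta)\ge\alpha|A_\theta|$. Thus
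$\Psi$ has a global minimizer $s$.

\emph{The minimizer gives the weights.}
Let $w_t=\exp(s_t/2)$ on $A$ and $w_t=0$ elsewhere, and let $\Pi_j$ be the
orthogonal projector onto $wV_j$. For $t\in A$ we have
$0=\partial\Psi/\partial s_t=\sum_j(\Pi_j)_{tt}-\beta$. For $t\notin A$ we have
$(\Pi_j)_{tt}=0$. Since diagonal entries of projectors are nonnegative, all of
them are at most $\alpha$.
\end{proof}

\begin{corollary}[Flattening]\label{cor:flat}
There is a nonzero function $\omega:\{\pm1\}^n\to\R_+$ such that each function
\begin{equation}\label{eq:piece}
  h_{i,S,z}(x)=\omega(x)\,a_i(x)\,\one[x_S=z]
\end{equation}
with $0\le i\le r$, $|S|\le2$, and $z\in\{\pm1\}^S$ satisfies
$\|h_{i,S,z}\|_\infty\le n^6\,\E h_{i,S,z}$.
\end{corollary}
\begin{proof}
There are $(r+1)(2n^2+1)<n^6$ choices of $(i,S,z)$. Apply
Lemma~\ref{lem:reweight} with $I=\{\pm1\}^n$ and $\alpha=n^62^{-n}$ to the
spaces spanned by the single vectors $\sqrt{a_i}\,\one[x_S=z]$, and set
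$\omega=w^2$. If $h=h_{i,S,z}$ is nonzero, the diagonal entries of the
corresponding projector are $h(x)/(2^n\E h)$.
\end{proof}

\subsection{Lifting the certificate to the slack functions}
Fix $\omega$ as in Corollary~\ref{cor:flat}. A \emph{piece} is a function
\eqref{eq:piece} with $|S|\le3$, together with its index $(i,S,z)$. We call $S$
its \emph{base}. A nonempty set $T\subseteq[n]\setminus S$ with $|S|+|T|\le3$ is
\emph{heavy} for the piece $h$ if
\[
  \bigl|\E[h\,x^T]\bigr|>\tfrac16\,\E h.
\]
\emph{Splitting} $h$ along $T$ writes it as the sum of the $2^{|T|}$ pieces with
base $S\cup T$ that extend $z$. A piece is \emph{reachable} if it arises from
some $\omega a_i$, the piece with empty base, by a possibly empty sequence of
splits along heavy sets.

\begin{lemma}[Number of pieces]\label{lem:count}
For each $i$ and each $j\le3$, there are $O(L^j)$ reachable pieces $h_{i,S,z}$
with $|S|=j$.
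\end{lemma}
\begin{proof}
A zero piece has no heavy sets. If $h\ne0$ has a base of size at most two, then
$h/\|h\|_\infty$ has mean at least $n^{-6}$. Corollary~\ref{cor:level} gives
\[
  \sum_{|T|\le j}\E[hx^T]^2\le9(4+12L)^j(\E h)^2,
\]
so $h$ has $O(L^j)$ heavy sets of size $j$. A base of size $j$ is reached by at
most three splits, along sets whose sizes sum to $j$. Multiplying the numbers of
choices proves the claim.
\end{proof}

Call a triple \emph{exceptional} if it is the base of a reachable piece, or if
it contains the two-element base of a reachable piece with $i=0$. By
Lemma~\ref{lem:count},
\begin{equation}\label{eq:exceptional}
  \#\{\text{exceptional triples}\}=O\bigl((r+1)L^3+nL^2\bigr).
\end{equation}
A reachable piece is \emph{critical for} $e=\{u,v\}$ if its base is $e$ and
$z_u=z_v$. Let $U_e$ be the linear span of $\omega N_e$ and all pieces that are
critical for $e$. Every function in $U_e$ vanishes whenever $e$ is cut. The
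space $U_e$ does not depend on any triple, and Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:dimension}
  \sum_e\dim U_e=O\bigl(n^2+(r+1)L^2\bigr).
\end{equation}

\begin{lemma}[Lifted certificate]\label{lem:lift}
Let $\tau$ be refuted and not exceptional. There are functions
$F_{\tau,e}\in U_e$, one for each pair $e\subset\tau$, whose sum
$g_\tau=\sum_{e\subset\tau}F_{\tau,e}$ satisfies
\[
  g_\tau\ge0,\qquad \E g_\tau>0,\qquad
  \|g_\tau\|_\infty\le n^6\,\E g_\tau,\qquad
  \E[D_\tau g_\tau]\ge\tfrac12\,\E g_\tau.
\]
\end{lemma}
\begin{proof}
\emph{Decomposing the refutation.}
Multiply \eqref{eq:refute} by $\omega$. On the right-hand side, split any piece
that has a heavy set contained in $\tau$ along such a set, and repeat. Bases
grow with each split and never equal $\tau$, because $\tau$ is not exceptional.
We thus write $\omega f_\tau$ as a nonnegative combination of reachable pieces,
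each with base $S\subsetneq\tau$ and without a heavy set in $\tau\setminus S$.

Let $G_{\tau,e}$ collect the terms that are critical for $e$, and let $g_\tau$
collect the terms that are not critical. Then
$F_{\tau,e}=\omega N_e-G_{\tau,e}$ belongs to $U_e$, and
$\sum_{e\subset\tau}F_{\tau,e}=g_\tau$.

\emph{Size of the sum.}
No piece obtained from $\omega a_0=\omega$ is critical, again because $\tau$ is
not exceptional. Hence $g_\tau\ge\varepsilon_\tau\omega\ge0$ and $\E g_\tau>0$.
The bound on $\|g_\tau\|_\infty$ follows by adding the bounds of
Corollary~\ref{cor:flat}.

\emph{Positivity of the certificate.}
Let $h$ be a piece occurring in $g_\tau$, with base $S$, and let $e\subset\tau$
be a pair. If $e\ne S$, then $e\setminus S$ is a nonempty subset of
$\tau\setminus S$. On the support of $h$, the functions $x^e$ and
$x^{e\setminus S}$ agree up to a fixed sign, so $\E[hx^e]\le\frac16\E h$. If
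$e=S$, then $x^e=-1$ on the support of $h$, since $h$ is not critical, and the
same inequality holds. Summing over the three pairs gives
$\E[D_\tau h]\ge\frac12\E h$. Adding over the pieces completes the proof.
\end{proof}

\subsection{Random halves of a spread subspace}
The functions $F_{\tau,e}$ may take both signs and may be arbitrarily large
compared with their sum. The next lemma needs information on only half of the
coordinates.

\begin{lemma}[Random halves]\label{lem:halves}
Let $V\subseteq\R^I$ be $\alpha$-spread, let $\sigma$ be uniform in
$\{\pm1\}^I$, and put $I^\pm=\{t:\sigma_t=\pm1\}$. With probability at least
$1-4|I|\exp(-1/(2312\alpha))$, every $\xi\in V$ that is nonnegative on $I^-$
satisfies
\begin{equation}\label{eq:halves}
  \sum_{t\in I^-}\xi_t-\sum_{t\in I^+}\xi_t\le\frac18\sum_{t\in I^-}\xi_t.
\end{equation}
\end{lemma}
\begin{proof}
We may assume $I\ne\varnothing$. Let $\Pi$ be the orthogonal projector onto $V$,
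let $K=\{\xi\in V:\sum_t|\xi_t|\le1\}$, and put
\[
  Z_1=\sup_{\xi\in K}\Bigl|\sum_t\sigma_t\xi_t\Bigr|,\qquad
  Z_2=\sup_{\xi\in K}\Bigl|\sum_t\sigma_t|\xi_t|\Bigr|.
\]
Since $\langle\sigma,\xi\rangle=\langle\Pi\sigma,\xi\rangle$ on $V$, we have
$Z_1\le\max_t|(\Pi\sigma)_t|$. The coordinate $(\Pi\sigma)_t$ is a sum of
independent signs whose squared coefficients add up to $\Pi_{tt}\le\alpha$.
Therefore, for $\theta>0$,
\[
  \E\exp(\theta Z_1)\le2|I|\exp(\theta^2\alpha/2).
\]
The same bound holds for $\E\exp(\theta Z_1/2)$ and, by
Theorem~\ref{thm:contraction}, for $\E\exp(\theta Z_2/2)$. Take $\kappa=1/17$
and $\theta=\kappa/(2\alpha)$. By Markov's inequality, each of $Z_1,Z_2$ exceeds
$\kappa$ with probability at most $2|I|\exp(-\kappa^2/(8\alpha))$, and
$\kappa^2/8=1/2312$.

Suppose that $Z_1,Z_2\le\kappa$ and that $\xi\in V$ is nonnegative on $I^-$.
Then
\[
  \sum_t|\xi_t|=2\sum_{t\in I^-}\xi_t+\sum_t\sigma_t|\xi_t|
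  \le2\sum_{t\in I^-}\xi_t+\kappa\sum_t|\xi_t|.
\]
The left-hand side of \eqref{eq:halves} is at most $\kappa\sum_t|\xi_t|$, hence
at most $\frac{2\kappa}{1-\kappa}\sum_{t\in I^-}\xi_t$. This factor equals
$1/8$.
\end{proof}

\section{Proof of the main theorem}
We first bound the number of refuted triples. The four problems then follow by
short reductions.

\begin{proposition}[Few triples are refuted]\label{prop:core}
For $n\ge17$, any $r$ nonnegative functions on $\{\pm1\}^n$ refute
$O(r\log^3n+n^2\log n)$ triples.
\end{proposition}
\begin{proof}
The claim is trivial for $r>n^3$, so we may use the setting of
Section~\ref{sec:build}. Let $\cT$ be the set of refuted triples that are not
exceptional, and put $\alpha=1/(23120L)$. By \eqref{eq:exceptional} and
\eqref{eq:dimension}, it suffices to show $\alpha|\cT|\le\sum_e\dim U_e$. Assume
the contrary, and fix the functions of Lemma~\ref{lem:lift} for all
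$\tau\in\cT$.

\emph{Weighting the triples.}
Set $F_{\tau,e}=0$ for $e\not\subset\tau$. For each pair $e$ let
$V_e\subseteq\R^{\cT}$ be the column space of the matrix
$(F_{\tau,e}(x))_{\tau,x}$. The rows of this matrix lie in $U_e$, so
$\dim V_e\le\dim U_e$. Lemma~\ref{lem:reweight} gives a nonzero
$w\in\R_+^{\cT}$ such that every $wV_e$ is $\alpha$-spread. Define
\[
  G(x)=\sum_{\tau\in\cT}w_\tau g_\tau(x),\qquad
  H(x)=\sum_{\tau\in\cT}w_\tau D_\tau(x)g_\tau(x).
\]
Lemma~\ref{lem:lift} and $|D_\tau|=2$ imply
\begin{equation}\label{eq:GH}
  G\ge0,\qquad \E G>0,\qquad \|H\|_\infty\le2n^6\,\E G,\qquad
  \E H\ge\tfrac12\,\E G.
\end{equation}

\emph{Almost every cut halves every space.}
Fix $e=\{u,v\}$ with $u<v$. The space $wV_e$ is supported on the triples of the
form $e\cup\{t\}$, which we index by their third vertex $t$. For uniform $x$,
the signs $\sigma_t=x_ux_t$ are independent and uniform. Call $x$ \emph{good} if
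the conclusion of Lemma~\ref{lem:halves} holds for $wV_e$ and these signs, for
every $e$. By a union bound,
\begin{equation}\label{eq:bad}
  \Pr[x\text{ is not good}]\le\binom n2\cdot4n\cdot n^{-10}\le2n^{-7}.
\end{equation}

\emph{A pointwise inequality.}
Let $x$ be good, and let $e$ be uncut in $x$. Consider the vector
$\xi=(w_\tau F_{\tau,e}(x))_\tau\in wV_e$. It depends on $x$, which is harmless
because Lemma~\ref{lem:halves} covers all vectors of the subspace at once. For
$\tau=e\cup\{t\}$ we have $D_\tau(x)=-2\sigma_t$.

If $\sigma_t=-1$, then $e$ is the only uncut pair in $\tau$. The functions
belonging to the other two pairs vanish at $x$, and therefore
$F_{\tau,e}(x)=g_\tau(x)\ge0$. So \eqref{eq:halves} applies and gives
\[
  \sum_{\tau\in\cT}w_\tau D_\tau(x)F_{\tau,e}(x)
  \le\frac14\sum_{\tau\in\cT_e(x)}w_\tau g_\tau(x),
\]
where $\cT_e(x)$ is the set of triples in $\cT$ whose only uncut pair is $e$. If
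$e$ is cut, both sides are zero. The sets $\cT_e(x)$ are pairwise disjoint, so
summing over $e$ yields $H(x)\le\frac14G(x)$.

\emph{Averaging.}
Together with \eqref{eq:GH} and \eqref{eq:bad}, this gives
\[
  \tfrac12\,\E G\le\E H\le\tfrac14\,\E G+2n^{-7}\cdot2n^6\,\E G
  =\Bigl(\frac14+\frac4n\Bigr)\E G.
\]
Since $\E G>0$ and $n\ge17$, this is impossible.
\end{proof}

The polyhedral statement in the introduction follows by applying
Lemma~\ref{lem:farkas} to $3-y_{uv}-y_{ut}-y_{tv}$, which equals $f_{\{u,v,t\}}$
on cuts.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let a relaxation of size $r$ with finite gap be given, and put
$m=\lfloor n/2\rfloor$. Split $[m]$ into parts $A,B,C$ of size at least
$\lfloor m/3\rfloor$. We assign a solution to each $x\in\{\pm1\}^m$, which turns
the slack functions into functions of $x$. We then show that they refute each of
the $\Omega(n^3)$ triples $\tau=\{u,v,t\}$ with $u\in A$, $v\in B$, $t\in C$,
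after adding at most $n^2$ further functions.

\emph{Min uncut.}
Extend $x$ to $[n]$ by fixed signs. The triangle on $\tau$ with unit weights has
optimum one and cost $f_\tau(x)$. Its LP value is positive, so
Lemma~\ref{lem:farkas} gives \eqref{eq:refute}.

\emph{Multicut.}
Name the demand pairs $\{j,j'\}$ for $j\in[m]$. Assign to $x$ the cut that gives
$j$ the sign $x_j$ and $j'$ the sign $-x_j$; a leftover vertex gets a fixed
sign. This cut separates all demand pairs. The path $u,v',t,u'$ with unit
weights joins a demand pair, so it has optimum one. Its cost is
$N_{uv}+N_{vt}+N_{tu}=f_\tau$, and Lemma~\ref{lem:farkas} applies again.

\emph{Correlation clustering.}
Obtain $\tilde x$ from $x$ by reversing the signs on $B$ and extending to $[n]$
by fixed signs, not all equal. Assign to $x$ the partition into the two sides of
$\tilde x$. The instance with positive unit edges $uv$ and $vt$ and the negative
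unit edge $ut$ has optimum one and cost $f_\tau(x)$.

\emph{Sparsest cut.}
Use the cut $\tilde x$, unit capacities on $uv$ and $vt$, and a unit demand on
$ut$. The optimum is one. Hence $\ell_c-\rho\ell_d\ge0$ on $Q$ for some
$0<\rho\le1$. By Lemma~\ref{lem:farkas}, the bracket in
\[
  f_\tau=\rho+\bigl[N_{uv}+N_{vt}-\rho(1-N_{ut})\bigr]+(1-\rho)N_{ut}
\]
is a nonnegative combination of $1$ and the slack functions. Thus $\tau$ is
refuted once we add the functions $N_e$.

In each case Proposition~\ref{prop:core} gives $n^3=O((r+n^2)\log^3n)$, and so
$r=\Omega(n^3/\log^3n)$. The upper bound on $s(n,g)$ comes from the standard
relaxations cited in the introduction.
\end{proof}

\paragraph{Monotone linear programs.}
Following \cite{OP}, consider a system $Ap\le b+By$ in the variables $p$, where
$B$ is entrywise nonnegative. It \emph{accepts} a graph if it is feasible when
$y$ is the incidence vector of that graph. The reduction below is the connection
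to small margins studied in \cite{Hrubes}.

\begin{corollary}[Triangle detection]\label{cor:monotone}
A monotone linear program that accepts every triangle of $K_n$ and rejects every
cut of $K_n$ has $\Omega(n^3/\log^3n)$ inequalities.
\end{corollary}
\begin{proof}
Let $y(x)$ be the incidence vector of the cut $x$. Farkas' lemma gives
$a(x)\in\R_+^r$ with $a(x)^{\mathsf T}A=0$ and $a(x)^{\mathsf T}(b+By(x))=-1$.
Put $\beta(x)=B^{\mathsf T}a(x)\ge0$, and let $\Lambda>0$ bound all entries of
all $\beta(x)$. For a triple $\tau$, let $\lambda_\tau\ge0$ be the slack vector
of a feasible solution for the triangle on $\tau$. Then
$a^{\mathsf T}\lambda_\tau=-1-\sum_e\beta_ey_e+\sum_{e\subset\tau}\beta_e$.
Since $N_e=1-y_e$, this rearranges to
\[
  \Lambda f_\tau=1+a^{\mathsf T}\lambda_\tau+\sum_{e\not\subset\tau}\beta_ey_e
  +\sum_{e\subset\tau}(\Lambda-\beta_e)N_e.
\]
Hence $r+2\binom n2$ nonnegative functions refute all triples, and
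Proposition~\ref{prop:core} applies.
\end{proof}

\section{Exact exponents for a fixed margin}\label{sec:margin}
With a margin, we can perturb the certificate so that all its relevant marginals
are strictly positive. There are then no critical pieces, and the logarithmic
factors disappear.

\subsection{A general lower bound}
For an injection $\pi:[m]\to[n]$ write $x_\pi=(x_{\pi(1)},\dots,x_{\pi(m)})$.
The \emph{pattern matrix} of $f:\Sigma^m\to\R_+$ has the entries $f(x_\pi)$. Its
nonnegative rank is the least number of functions $\Sigma^n\to\R_+$ whose
nonnegative combinations include all functions $x\mapsto f(x_\pi)$.

\begin{theorem}[Certificates with positive marginals]\label{thm:margin}
Let $1\le k\le m\le n$, $q=|\Sigma|$, and $f:\Sigma^m\to\R_+$. Suppose that
$D:\Sigma^m\to\R$ and $\theta,\gamma>0$ satisfy $\E[Df]\le-\gamma$ and
$\E[D\mid z_S]\ge\theta$ for all $S\subseteq[m]$ with $|S|<k$. Then the pattern
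matrix of $f$ has nonnegative rank at least
\[
  c_m\,\frac{\gamma}{\|f\|_\infty\|D\|_\infty}
  \left(\frac{\theta^2n}{q^m\|D\|_\infty^2}\right)^{k},
\]
where $c_m>0$ depends only on $m$.
\end{theorem}
\begin{proof}
Write $f(x_\pi)=\sum_{i=1}^r\lambda_{\pi,i}a_i(x)$ with nonnegative terms and
$\|a_i\|_\infty=1$. Then $\lambda_{\pi,i}\le\|f\|_\infty$. Let
$\nu_i(\pi)=\max\{0,-\E_x[D(x_\pi)a_i(x)]\}$. Multiplying by $D(x_\pi)$ and
averaging gives
\begin{equation}\label{eq:hyperplane}
  \gamma\le\|f\|_\infty\sum_{i=1}^r\E_\pi\nu_i(\pi).
\end{equation}

Fix $a=a_i$, let $\mu=\E a$, and put $\delta=\theta/(2^m\|D\|_\infty)$. Let $J$
be the union of all $T$ with $|T|\le m$ and $\|a^{=T}\|_2>\delta\mu$. By
Corollary~\ref{cor:level},
\[
  |J|\le9m\,\delta^{-2}q^m\bigl(2+\ln(1/\mu)\bigr)^m.
\]
Let $P$ be the image of $\pi$, and let $S=P\cap J$. Every $T\subseteq P$ with
$T\not\subseteq S$ has $\|a^{=T}\|_2\le\delta\mu$. If $|S|<k$, it follows that
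\[
  \E[D(x_\pi)a]=\E\bigl[D(x_\pi)\,\E[a\mid x_S]\bigr]
  +\sum_{T\subseteq P,\ T\not\subseteq S}\E[D(x_\pi)a^{=T}]
  \ge\theta\mu-2^m\|D\|_\infty\delta\mu=0.
\]
The event $|S|\ge k$ has probability at most $\binom mk(|J|/n)^k$ for uniform
$\pi$, and always $\nu_i(\pi)\le\|D\|_\infty\mu$. Since
$\mu(2+\ln(1/\mu))^{mk}$ is bounded on $(0,1]$ in terms of $m$, we obtain
\[
  \E_\pi\nu_i(\pi)\le C_m\|D\|_\infty
  \left(\frac{q^m\|D\|_\infty^2}{\theta^2n}\right)^{k}.
\]
Substituting this into \eqref{eq:hyperplane} proves the theorem.
\end{proof}

\subsection{Optimality of the Sherali--Adams hierarchy}
A \emph{conical $d$-junta} is a sum of nonnegative functions that each depend on
at most $d$ variables. The conical junta degree of $f$ is the least such $d$.

\begin{corollary}[Pattern matrices]\label{cor:pattern}
If $f:\Sigma^m\to\R_+$ has conical junta degree $k\ge1$, then its pattern matrix
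has nonnegative rank $\Theta(n^k)$, with constants depending on $f$.
\end{corollary}
\begin{proof}
The $q^k\binom nk$ indicators $\one[x_S=z]$ with $|S|=k$ give the upper bound.
The conical $(k-1)$-juntas form a polyhedral cone that does not contain $f$.
Separation gives $D_0$ with $\E[D_0f]<0$ and $\E[D_0\mid z_S]\ge0$ for $|S|<k$.
Apply Theorem~\ref{thm:margin} to $D_0+\theta$ for a small $\theta>0$.
\end{proof}

For example, $D_\tau$ shows that $f_\tau-\varepsilon$ has conical junta degree
three for $0<\varepsilon\le1$. So for fixed $\varepsilon$, a relaxation of
$\CUT_n$ that satisfies all inequalities $y_{uv}+y_{ut}+y_{tv}\le3-\varepsilon$
needs $\Omega(n^3)$ inequalities.

Now fix finitely many predicates on $\Sigma$, each of arity at most $d$. For an
instance $I$ of the resulting constraint satisfaction problem, let $\val_I(x)$
be the fraction of constraints that $x$ satisfies. An LP relaxation is a
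\emph{$(c,s)$-approximation} if $\sup_Q\ell_I\le c$ whenever
$\max_x\val_I(x)\le s$. The degree-$d$ Sherali--Adams relaxation has $O(n^d)$
inequalities. By duality, its value is at most $c$ exactly when $c-\val_I$ is a
conical $d$-junta.

\begin{corollary}[Exact exponent]\label{cor:csp}
Fix $s<c$. If degree-$d$ Sherali--Adams fails to be a $(c,s)$-approximation on
some instance, then every $(c,s)$-approximation on $n$ variables has size
$\Omega(n^{d+1})$, with a constant depending on that instance and on $c$. If
moreover degree $d+1$ succeeds on all instances, the minimum size is
$\Theta(n^{d+1})$.
\end{corollary}
\begin{proof}
For the failing instance $I$, the function $f=c-\val_I$ is nonnegative and is
not a conical $d$-junta. Every copy of $I$ among the $n$ variables has optimum
at most $s$. By Lemma~\ref{lem:farkas}, a $(c,s)$-approximation of size $r$
gives a nonnegative factorization of the pattern matrix of $f$ with $r+1$ terms.
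Now apply Corollary~\ref{cor:pattern}.
\end{proof}

\subsection{Feedback arc set}
In \emph{feedback arc set}, the solutions are the linear orders of $[n]$, and
the cost is the weight of the backward arcs of a given digraph. The relaxation
by directed triangle inequalities has size $O(n^3)$ and gap
$O(\log n\log\log n)$ \cite{Seymour}.

\begin{corollary}[Linear orders]\label{cor:fas}
Every LP relaxation of feedback arc set with gap at most $g$ has size at least
$c\,n^3/g^{23}-1$, for an absolute constant $c>0$. In particular, gap $n^{o(1)}$
requires size $n^{3-o(1)}$.
\end{corollary}
\begin{proof}
Let $q=\lceil12g\rceil$ and $\Sigma=\{0,\dots,q-1\}$. For $x\in\Sigma^n$, sort
the vertices by $x_v$, break ties uniformly at random, and average each slack
function over the resulting order. With indices modulo three, the average cost
of a directed triangle is
\[
  f_0(z)=\sum_{j=1}^3\Bigl(\one[z_j>z_{j+1}]+\tfrac12\one[z_j=z_{j+1}]\Bigr).
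\]
A directed triangle has optimum one. By Lemma~\ref{lem:farkas}, the pattern
matrix of $f=f_0-1/g$ therefore has nonnegative rank at most $r+1$. Put
\[
  D_0(z)=q\sum_{j=1}^3\one[z_{j+1}\equiv z_j+1\bmod q]-2.
\]
Its marginal on $(z_j,z_{j+1})$ is $q\,\one[z_{j+1}\equiv z_j+1\bmod q]\ge0$.
Thus $\E D_0=1$ and $\E[D_0f_0]=3/q$, while $\E f_0=3/2$. For $\theta=1/(6g)$
and $D=D_0+\theta$ we get $\E[Df]\le-1/(2g)$ and $\|D\|_\infty=O(g)$. Apply
Theorem~\ref{thm:margin} with $m=k=3$.
\end{proof}

\begin{remark}[The dependence on the gap]
Theorem~\ref{thm:main} is false for feedback arc set. As in \cite{MTZ}, use
positions $p_v\in[1,n]$, backward indicators $b_{uv}\in[0,1]$, and the $O(n^2)$
inequalities $p_u+1\le p_v+nb_{uv}$. Every directed cycle then contains an arc
with $b_{uv}\ge1/n$. Deleting all such arcs shows that the gap is at most $n$.
\end{remark}

\section{Semidefinite relaxations of linear and quadratic size}\label{sec:sdp}
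An SDP relaxation is defined as in Definition~\ref{def:lp}, with $Q$ an affine
slice of a positive semidefinite cone. Its size is the matrix order. We recall
two known constructions \cite{GW,Laurent} to show that
Theorem~\ref{thm:main} is specific to LPs.

\begin{proposition}[Small SDP relaxations]\label{prop:sdp}
Min uncut has an SDP relaxation of size $n$ with gap at most $n^2$, and one of
size $\binom n2+1$ with gap $O(\log n)$.
\end{proposition}
\begin{proof}
\emph{Size $n$.}
Take the Gram matrices of unit vectors $\nu_1,\dots,\nu_n$, and represent
$N_{uv}$ by $\frac14\|\nu_u+\nu_v\|^2$. Along an odd cycle, the alternating sum
of the vectors $\nu_u+\nu_v$ has norm two. Some edge of the cycle therefore has
$\frac14\|\nu_u+\nu_v\|^2\ge n^{-2}$. Deleting all such edges leaves a bipartite
graph and costs at most $n^2$ times the objective value.

\emph{Size $\binom n2+1$.}
Index $Y\succeq0$ by $\varnothing$ and the pairs. Require a unit diagonal, and
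require that $Y_{S,T}$ depends only on $S\triangle T$. Set
$y_e=(1-Y_{\varnothing,e})/2$. Choose signs $s_e$ with product one on the three
pairs of a triple. The quadratic form $Y$, evaluated at the vector with entry
$1$ at $\varnothing$ and entries $s_e$ at these pairs, equals
$4(1+\sum_es_eY_{\varnothing,e})$. Nonnegativity for the four choices of signs
gives the four triangle inequalities. Hence $y\in\MET_n$, and the gap is
$O(\log n)$.
\end{proof}

Thus a finite gap for min uncut needs near-cubic LP size, but only linear SDP
size. The comparison persists if one counts scalar variables, since the first
relaxation has only $O(n^2)$ of them.

\section*{AI use statement}
This manuscript was produced by an AI system. The proofs have not been
formalized or machine-checked.

\end{document}
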